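\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathsf E}
\newcommand{\K}{\mathsf K}
\newcommand{\M}{\mathsf M}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\epsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Cap}{\operatorname{Cap}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Extremal polynomials and fractal continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

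\begin{abstract}
We find the asymptotic behaviour of the Widom factors $\cW_n$ for Chebyshev polynomials of fractal continua. For the Koch snowflake, and for every self-similar quasidisk, $\cW_n$ converges to a limit greater than $1$. For every connected polynomial Julia set, $\cW_n$ is a continuous periodic function of $\log n$. For the Mandelbrot set, $\cW_n$ is asymptotic to the geometric mean, with respect to harmonic measure, of the Widom factors of the quadratic Julia sets. All three results come from one formula: if a continuum is rough at all small scales, then $\log\cW_n$ is asymptotically the average value of a local extremal problem for its Green's function.
\end{abstract}

\maketitle

\noindent{\bf Keywords} Chebyshev polynomials, Widom factors, harmonic measure, Koch snowflake, Julia sets, Mandelbrot set

\medskip

\noindent{\bf Mathematics Subject Classification} 41A50, 30C10, 30C85, 37F10

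\section{Introduction}

Let $\E\subset\C$ be a continuum, that is, a compact connected set with more than one point. Exactly one monic polynomial of degree $n$ has least supremum norm on $\E$. This is the Chebyshev polynomial $T_n^\E$, and its size is measured by the Widom factor
\[
\cW_n(\E):=\frac{\|T_n^\E\|_\E}{\Cap(\E)^n}\geq 1.
\]
Neither rescaling $\E$ nor filling its holes changes this number. We therefore assume that $\Cap(\E)=1$ and that $\C\setminus\E$ is connected. We write
\begin{itemize}
\item $G$ for the Green's function with pole at $\infty$, extended by $0$ on $\E$,
\item $\mu_\E$ for the equilibrium measure, and $d(z)=\dist(z,\E)$,
\item $\psi(\zeta)=\Psi(e^{-i\zeta})$, where $\Psi(w)=w+O(1)$ maps $|w|>1$ conformally onto $\C\setminus\E$.
\end{itemize}
Thus $\psi$ is $2\pi$-periodic on the upper half-plane $\HH$, and $G(\psi(\zeta))=\Im\zeta$.

The behaviour of $\cW_n$ for large $n$ has been studied since Faber \cite{Faber}, who showed that $\cW_n\to1$ for analytic Jordan curves. Widom \cite{Widom} treated smooth curves, and Mi\~na-D\'iaz, Rubin and Wennman \cite{MRW} allowed corners and cusps. Buchecker, Eichinger, Rubin and Wennman \cite{BERW} recently found the limit for analytic arcs. Christiansen, Eichinger and Rubin \cite{CER} proved that $\cW_n\to2$ for the stars $\E_m=\{z:z^m\in[-2,2]\}$. They conjectured the same for all balanced trees, a family which is dense among continua \cite{Bishop}.

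These results concern piecewise smooth sets, where good trial polynomials can be written down. We ask what happens when the boundary does not become straight under magnification.

\subsection{Widom factors of fractal sets}

Andrievskii \cite{And} and Andrievskii and Nazarov \cite{AN} proved that $\cW_n$ is bounded for quasidisks. Christiansen, Simon and Zinchenko \cite[Section 5]{CSZ4} discuss the Koch snowflake and Julia sets as test cases for boundedness. We know of no fractal continuum for which the asymptotics of the full sequence $\cW_n$ appear in the literature.

\begin{definition}\label{def:ss}
Let $\E$ be a closed quasidisk whose boundary contains no arc of a circle or line. We call $\E$ \emph{self-similar} if there are $c>0$ and an open disk $V$ with centre $v\in\partial\E$ such that the following holds. For all $\xi\in\partial\E$ and $0<r\le1$, some M\"obius map $\gamma$ satisfies
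\[
\gamma(V)\subset B(\xi,r),\qquad |\gamma'(v)|\ge cr,\qquad \gamma(V\cap\E)=\gamma(V)\cap\E .
\]
\end{definition}

The Koch snowflake is self-similar. Take $V$ inside the rhombus with angles $\pi/3$ and $2\pi/3$ whose long diagonal is a side of the initial triangle, and use the similarities that carry this side to the sides of the later polygons.

\begin{theorem}\label{thm:koch}
If $\E$ is a self-similar quasidisk, for example the Koch snowflake, then $\cW_n(\E)$ converges to a finite limit greater than $1$.
\end{theorem}

Next let $\K$ be the filled Julia set of a polynomial of degree $m\ge2$. Widom factors are preserved by polynomial preimages \cite{KB,CSZ3}, so
\begin{equation}\label{KB}
\cW_{mn}(\K)=\cW_n(\K).
\end{equation}
This identity does not relate neighbouring degrees, which on other sets can behave very differently. For instance, $\cW_{2m}(\E_m)=2$ while $\cW_{2m-1}(\E_m)\to4$ as $m\to\infty$ \cite{CER}. The next theorem needs neither hyperbolicity nor local connectivity.

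\begin{theorem}\label{thm:julia}
If $\K$ is connected, there is a continuous function $\Lambda$ on $(0,\infty)$ such that
\[
\Lambda(mt)=\Lambda(t)\quad\text{and}\quad \cW_n(\K)=\Lambda(n),\quad n\ge1 .
\]
In particular, the limit points of $\cW_n(\K)$ fill the interval $[\min\Lambda,\max\Lambda]$.
\end{theorem}

\begin{remark}
The function $\Lambda$ need not be constant. For $P(z)=z^2+i$ we have $\cW_1\le(1+\sqrt5)/2$. Lagrange interpolation at the four points $P^{-1}(\pm\beta)$, where $\beta\approx1.300-0.625i$ is a fixed point, gives $\cW_3>1.85$.
\end{remark}

The Mandelbrot set $\M$ satisfies no identity like \eqref{KB} that we could use. Its Widom factors are nevertheless governed by those of the filled Julia sets $\K_c$ of $z^2+c$.

\begin{theorem}\label{thm:mandel}
As $n\to\infty$,
\[
\log\cW_n(\M)=\int\log\cW_n(\K_c)\,d\mu_\M(c)+o(1).
\]
In particular,
\[
\lim_{k\to\infty}\cW_{2^k}(\M)=\exp\int\log\Bigl(\max_{z\in\K_c}|z|\Bigr)d\mu_\M(c).
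\]
\end{theorem}

\subsection{A local formula for $\cW_n$}

Apart from disks and segments, all the sets above turn out to have the following property.

\begin{definition}
A continuum is \emph{rough} if
\[
\lim_{\delta\to0}\,\limsup_{s\to0}\,\Bigl|\Bigl\{x\in[0,2\pi]:s\Bigl|\frac{\psi''(x+is)}{\psi'(x+is)}\Bigr|<\delta\Bigr\}\Bigr|=0 .
\]
\end{definition}

For $\zeta=x+is$ with $0<s\le1$, we magnify the Green's function near $\psi(\zeta)$ by setting
\[
L_\zeta(w)=\psi(\zeta)+s\psi'(\zeta)w,\qquad u_\zeta=\frac1s\,G\circ L_\zeta .
\]
Note that $u_\zeta(0)=1$. For $Y\ge1$, define
\begin{align*}
\ell_Y(u)&=Y-\sup\bigl\{\log|f(0)|: f\text{ is holomorphic and }|f|\le e^{Yu}\text{ in }|w|<Y\bigr\},\\
A_Y(s)&=\frac1{2\pi}\int_0^{2\pi}\ell_Y(u_{x+is})\,dx .
\end{align*}
If $s=Y/n$, then $Yu_\zeta=nG\circ L_\zeta$. So $\ell_Y$ measures how nearly the Bernstein--Walsh bound $e^{nG}$ can be attained at $\psi(\zeta)$ by a function defined only on a small disk around that point. The radius of this disk tends to $0$ as $n\to\infty$. Our main result is that these local problems determine the Chebyshev norms.

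\begin{theorem}\label{thm:main}
If $\E$ is a rough continuum, then
\[
\lim_{Y\to\infty}\,\limsup_{n\to\infty}\,\bigl|\log\cW_n(\E)-A_Y(Y/n)\bigr|=0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
If $\E$ is rough, then $\liminf\cW_n(\E)>1$. Moreover, $\cW_n(\E)-\cW_{n'}(\E)\to0$ whenever $n\to\infty$ and $n'/n\to1$.
\end{corollary}

\begin{remark}
Roughness cannot be dropped. For an interval, $A_Y(s)\to0$ as $s\to0$, while $\cW_n=2$.
\end{remark}

We do not build nearly optimal polynomials. We work instead with the dual measure of the Chebyshev problem, a classical object that is also central in \cite{BERW}, and show that no local competitor can beat $T_n^\E$. The reason is that harmonic measures on different sides of a rough boundary are mutually singular. The use of this singularity in approximation goes back to Browder and Wermer \cite{BW}. Taking limits of magnifications at a random point is an idea borrowed from scenery flows \cite{BFU} and local limits of graphs \cite{BS}.

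\subsection{Outline}

Section \ref{sec:unif} contains estimates valid for all continua, and Section \ref{sec:blow} introduces blow-ups. Section \ref{sec:jump} proves a comparison lemma for Cauchy transforms, from which Theorem \ref{thm:main} and Corollary \ref{cor} follow in Section \ref{sec:main}. Theorem \ref{thm:koch} is proved in Section \ref{sec:ss}, and Theorems \ref{thm:julia} and \ref{thm:mandel} in Section \ref{sec:dyn}. Section \ref{sec:out} lists open questions. The appendix recalls a construction of Dzyadyk.

\section{Uniform estimates for continua}\label{sec:unif}

In this section all constants are absolute. Fix $0<s\le1$ and write $z_x=\psi(x+is)$. By Koebe's distortion theorems, there is $\beta>0$ such that
\begin{equation}\label{koebe}
d(z_x)\asymp s|\psi'(x+is)|,\qquad d(z_{x+t})+|z_{x+t}-z_x|\le Cd(z_x)(1+|t|/s)^\beta .
\end{equation}
Since $\psi$ is injective on a period strip, integrating $|\psi'|^2$ over heights between $s$ and $2s$ gives, for all $\xi\in\C$ and $r>0$,
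\begin{equation}\label{area}
\int_{\{x\in[0,2\pi]\,:\,d(z_x)+|z_x-\xi|\le r\}}d(z_x)^2\,dx\le Csr^2 .
\end{equation}
For a finite positive measure $\lambda$ on $\C$, put
\[
k(z,\xi)=\Bigl(\frac{d(z)}{d(z)+|z-\xi|}\Bigr)^3,\qquad M_\lambda(x+is)=\frac1s\int k(z_x,\xi)\,d\lambda(\xi).
\]
It will be important that the exponent in the next lemma exceeds $1/2$.

\begin{lemma}\label{lem:max}
For every interval $I$ with $s\le|I|\le2\pi$,
\[
\frac1{|I|}\int_IM_\lambda(x+is)^{2/3}dx\le C\Bigl(\frac{\|\lambda\|}{|I|}\Bigr)^{2/3}.
\]
\end{lemma}

\begin{proof}
Take $I$ closed, and let $N(x)=s^{-1}\int_Ik(z_x,z_t)\,dt$. We claim that
\begin{equation}\label{schur}
\frac1s\int_Ik(z_x,\xi)N(x)^{-1/3}dx\le C,\qquad \xi\in\C .
\end{equation}
Let $r(x)=d(z_x)+|z_x-\xi|$ attain its minimum $r_0$ on $I$ at $x_0$. By \eqref{koebe},
\[
r(t)\le Cr_0(1+|t-x_0|/s)^\beta .
\]
Suppose that $2^jr_0\le r(x)<2^{j+1}r_0$. Taking $t=x$ shows that $|I|\ge cs2^{j/\beta}$. Hence the points $t\in I$ with $|t-x_0|\le s2^{j/\beta}$ have measure at least $cs2^{j/\beta}$. They satisfy $r(t)\le Cr(x)$, and so $k(z_x,z_t)\ge ck(z_x,\xi)$. Therefore $N(x)\ge c2^{j/\beta}k(z_x,\xi)$, and
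\[
k(z_x,\xi)N(x)^{-1/3}\le C2^{-j/(3\beta)}\,d(z_x)^2/r(x)^2 .
\]
Applying \eqref{area} and summing over $j\ge0$ proves \eqref{schur}.

Integrate \eqref{schur} against $\lambda$, and also against the image of $dt|_I$ under $t\mapsto z_t$. This gives $\int_IM_\lambda N^{-1/3}\le C\|\lambda\|$ and $\int_IN^{2/3}\le C|I|$. By H\"older's inequality,
\[
\int_IM_\lambda^{2/3}\le\Bigl(\int_IM_\lambda N^{-1/3}\Bigr)^{2/3}\Bigl(\int_IN^{2/3}\Bigr)^{1/3}\le C\|\lambda\|^{2/3}|I|^{1/3}.\qedhere
\]
\end{proof}

The following is a standard consequence of Dzyadyk's method \cite{DS}. A proof is in the appendix.

\begin{lemma}\label{lem:dz}
If $0<G(z)\le1$, there is a polynomial $g_z$ of degree at most $1/G(z)$ such that $g_z(z)=1$ and $|g_z(\xi)|\le Cd(z)/|z-\xi|$ for $\xi\in\E$.
\end{lemma}

Together, the two lemmas show that the Bernstein--Walsh inequality is sharp up to a constant.

\begin{lemma}\label{lem:bw}
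For all $n\ge0$ and $z\notin\E$, there is a polynomial $Q$ of degree at most $n$ with $\|Q\|_\E\le1$ and $|Q(z)|\ge ce^{nG(z)}$.
\end{lemma}

\begin{proof}
If $nG(z)\le8$, take $Q=1$. If $n\le3$, take $Q(\xi)=(\xi-a)^n/4^n$, where $a\in\E$ is farthest from $z$. Otherwise put $s=4/n$, so that $s\le1$ and $G(z)\ge2s$.

By the Hahn--Banach theorem, there is a measure $\nu$ on $\E$ such that $\int p\,d\nu=p(z)$ for $\deg p\le n$, and $\|\nu\|$ is the largest possible value of $|Q(z)|$. Let
\[
R(w)=\int\frac{d(\delta_z-\nu)(\xi)}{w-\xi}=O(w^{-n-2}).
\]
If $\deg p\le n+1$, then $\delta_z-\nu$ annihilates $\xi\mapsto(p(w)-p(\xi))/(w-\xi)$. Hence $pR$ is the Cauchy transform of $p\cdot(\delta_z-\nu)$. For $w=\psi(x+is)$, take $p(\xi)=g_w(\xi)^3(\xi-z)/(w-z)$. Harnack's inequality gives $|w-z|\ge d(w)/3$, so $|p(\xi)|\le Cd(w)^2/|w-\xi|^2$ on $\E$. Since $p(w)=1$ and $p(z)=0$, the function $H=(R\circ\psi)\psi'e^{-in\zeta}$ satisfies
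\[
|H(x+is)|\le CM_{|\nu|}(x+is).
\]

Use the variable $v=e^{i\zeta+s}$. Then $H/v$ is holomorphic in the closed unit disk except for a simple pole $v_0$, with residue of modulus $e^{nG(z)}$. Moreover, $\delta:=1-|v_0|\ge s/2$. The Poisson kernel at $v_0$ is at most $C\sum_{j\ge1}2^{-j}|I_j|^{-1}1_{I_j}$ for intervals of length $|I_j|=\min(2^j\delta,2\pi)$. Remove the pole with a Blaschke factor, and apply subharmonicity and Lemma \ref{lem:max}. We obtain
\[
\Bigl(\frac{e^{nG(z)}}{1-|v_0|^2}\Bigr)^{2/3}\le C\Bigl(\frac{\|\nu\|}{\delta}\Bigr)^{2/3},
\]
which is the assertion.
\end{proof}

Letting $z\to\infty$ in Lemma \ref{lem:bw} bounds $\cW_n$. Taking $n=\lfloor Y/s\rfloor$ and $f=Q\circ L_\zeta$ bounds $\ell_Y$. Thus, for every continuum,
\begin{equation}\label{bounded}
1\le\cW_n(\E)\le C,\qquad 0\le\ell_Y(u_\zeta)\le C .
\end{equation}
The first bound is the one asked for in \cite[Section 5]{CSZ4}. Here it serves only as a tool.

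\section{Blow-ups of the Green's function}\label{sec:blow}

The \emph{blow-up} of $\E$ at $\zeta=x+is$ is the pair $(u_\zeta,\phi_\zeta)$, where
\[
\phi_\zeta(\omega)=L_\zeta^{-1}\bigl(\psi(x+s\omega)\bigr),\qquad\omega\in\HH .
\]
It satisfies $\phi(i)=0$, $\phi'(i)=1$ and $u(\phi(\omega))=\Im\omega$. We give such pairs the topology of locally uniform convergence on $\C$ and on $\HH$. The functional $\ell_Y$ is continuous, because
\[
|\ell_Y(u)-\ell_Y(\tilde u)|\le Y\max_{|w|\le Y}|u(w)-\tilde u(w)| .
\]
Let $\PP_s$ be the law of the blow-up at $x+is$ when $x$ is uniform in $[0,2\pi]$.

\begin{lemma}\label{lem:tight}
The laws $\PP_s$, for all continua and all $0<s\le1$, form a tight family.
\end{lemma}

\begin{proof}
The maps $\phi_\zeta$ form a normal family by Koebe's theorem. By Beurling's estimate, $\E\cap B(z,2d(z))$ has harmonic measure at least $c$ at $z$. Harnack's inequality then gives
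\[
\min(G(z),1)\le C\mu_\E\bigl(B(z,2d(z))\bigr).
\]
Also $G\le\log(d+4)$. It follows that $u_\zeta(w)\le CM_{\mu_\E}(\zeta)(1+|w|)^4$. By Lemma \ref{lem:max}, the probability that $M_{\mu_\E}(\zeta)>B$ is at most $CB^{-2/3}$. Finally, $u_\zeta$ vanishes on a continuum of diameter at least $c$ and is positive and harmonic off it. By Beurling's estimate again, a locally bounded family of such functions is equicontinuous.
\end{proof}

For $\omega=t+iy$, the blow-up at $x+s\omega$ is obtained from the one at $x+is$ by \emph{recentring}:
\begin{equation}\label{recentre}
u^\omega(w)=\frac{u(\phi(\omega)+y\phi'(\omega)w)}{y},\qquad
\phi^\omega(\cdot)=\frac{\phi(t+y\,\cdot)-\phi(\omega)}{y\phi'(\omega)} .
\end{equation}
This operation is jointly continuous, carries $\PP_s$ to $\PP_{sy}$, and is the identity for $\omega=i$. By Lemma \ref{lem:tight} and \eqref{bounded},
\begin{equation}\label{uc}
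A_Y(s)\text{ is a uniformly continuous function of }\log s .
\end{equation}

A \emph{limit law} of $\E$ is a weak limit of $\PP_{s_j}$ with $s_j\to0$. Under a limit law, $\phi$ is almost surely univalent on $\HH$. We call a conformal map \emph{twisting} if its derivative has a finite nonzero nontangential limit only on a null set.

\begin{lemma}\label{lem:rough}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\E$ is rough;
\item[(ii)] under every limit law, $\phi$ is almost surely twisting;
\item[(iii)] under every limit law, $\phi$ is almost surely not affine.
\end{enumerate}
Suppose they hold, $s_j\to0$, and $X_j\subset[0,2\pi]$ satisfy $\inf|X_j|>0$. Then along a subsequence there are $x_j\in X_j$ such that the blow-ups at $x_j+is_j$ converge to a pair with $\phi$ twisting.
\end{lemma}

\begin{proof}
Put $b(t+iy)=y|\phi''/\phi'|(t+iy)$. If (i) holds and $\PP$ is a limit law, then recentring gives $\PP(b(\omega)<\delta)\le\eps(\delta)$ for all $\omega$, where $\eps(\delta)\to0$ as $\delta\to0$. If $\phi'$ has a finite nonzero nontangential limit at $t$, then $b(t+iy)\to0$ as $y\to0$. By Fatou's lemma this has probability $0$ for each $t$, and Fubini's theorem gives (ii). Clearly (ii) implies (iii).

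If (i) fails, there are $\eps>0$ and a limit law with $\PP(b(t+i)=0)\ge\eps$ for all real $t$. With positive probability $\phi''(\cdot+i)$ then vanishes on a set of positive measure, so (iii) fails.

For the last assertion, push Lebesgue measure on $X_j$ forward to the space of pairs. A subsequence converges to a nonzero measure dominated by a multiple of a limit law. Its support contains a pair with $\phi$ twisting, and every point of the support is a limit of the required kind.
\end{proof}

We shall use one more observation. A univalent map $\phi$ has finite nontangential limits almost everywhere. If $\Theta$ is entire and nonconstant, Privalov's uniqueness theorem therefore shows that
\begin{equation}\label{privalov}
\Theta'\circ\phi\text{ has finite nonzero nontangential limits almost everywhere.}
\end{equation}

\section{Cauchy transforms on twisting boundaries}\label{sec:jump}

A measure on a line is recovered from the values of its Cauchy transform on both sides. We now show that on a twisting boundary one side is enough to compare two measures. We use three known results.

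\begin{enumerate}
\item[(a)] If $\phi$ is twisting, its boundary function maps a set of full measure into a set of zero length. If $\phi$ is not twisting, harmonic measure is not singular to length. These are theorems of Makarov and McMillan; see \cite[Chapter VI]{GM} or \cite[Chapter 6]{Pom}.
\item[(b)] If $U$ and $U'$ are disjoint simply connected domains, their harmonic measures at fixed base points satisfy $\omega_U(B(\xi,r))\,\omega_{U'}(B(\xi,r))\le Cr^2$. This follows from the Ahlfors--Beurling distortion estimate; see \cite{BCGJ} and \cite[Chapters IV and VI]{GM}.
\item[(c)] Let $X$ be compact with connected complement, and let $\eta$ be a measure on $X$ that annihilates all polynomials. Then $\eta$ vanishes on every Borel subset of $\partial X$ that has zero harmonic measure in each component of the interior of $X$. This is E.~Bishop's extension of the F.~and M.~Riesz theorem \cite{EB,Gam}, applied after sweeping $\eta$ to $\partial X$.
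\end{enumerate}

\begin{lemma}\label{lem:jump}
Let $\phi$ be univalent and twisting on $\HH$. Let $S_1,S_2\in L^1_{\rm loc}(\C)$ be holomorphic on $\phi(\HH)$, and suppose that $\db S_1$ and $\db S_2$ are locally finite measures with $|\db S_1|\le\db S_2$. If the functions $F_l=i(S_l\circ\phi)\phi'$ have finite nontangential limits almost everywhere, then these limits satisfy
\[
F_2\ge0\quad\text{and}\quad|F_1|\le F_2\qquad\text{a.e.\ on }\R .
\]
\end{lemma}

\begin{proof}
Let $X\subset\R$ be a compact set of positive measure and diameter less than $1$, on which $\phi$, $F_1$ and $F_2$ converge uniformly in the cones $\{t+iy:|t-x|\le y\}$, $x\in X$. By Egorov's theorem, countably many such sets cover almost all of $\R$. The domain
\[
D=\{t+iy:\dist(t,X)<y<1\}
\]
has a rectifiable Jordan boundary, and $\phi,F_1,F_2$ are continuous on $\overline D$. Put $U=\phi(D)$. Let $\chi$ be smooth, compactly supported, and equal to $1$ near $\overline U$. Stokes' theorem on $D$ gives
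\[
\eta_l:=\db\bigl(\chi S_l1_{\C\setminus U}\bigr)=\chi\,\db S_l+S_l\,\db\chi-\tfrac12\,\phi_*\bigl(F_l\,d\zeta|_{\partial D}\bigr).
\]
So $\eta_l$ is a measure on $\C\setminus U$. It annihilates all polynomials in $1/(w-a)$, where $a\in U$. After a M\"obius transformation, (c) shows that $\eta_l$ vanishes on every Borel subset of $\partial U$ that is null for $\omega_{U'}$ for all components $U'$ of $\overline\C\setminus\overline U$.

The set $\phi(X)$ is disjoint from $\phi(\HH)$, which contains $\phi(\partial D\setminus X)$. Hence on $\phi(X)$ the measure $\omega_U$ is equivalent to $\phi_*(dt|_X)$. By (a), it is carried there by a set of zero length. It is therefore singular there to each $\omega_{U'}$. Otherwise, by differentiation of measures, this set would have a subset of positive $\omega_U$-measure on which $\omega_{U'}(B(\xi,r))\ge c\,\omega_U(B(\xi,r))$ for all $r<r_0$. By (b) we would have $\omega_U(B(\xi,r))\le Cr$ on that subset, and its length would be positive.

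Thus there is a Borel set $Z\subset\phi(X)$ that carries $\phi_*(dt|_X)$ and satisfies $\eta_1(Z)=\eta_2(Z)=0$. This says that $\int_XF_l\,dt=2\,\db S_l(Z)$. Consequently $\int_XF_2\,dt$ is nonnegative and $|\int_XF_1\,dt|\le\int_XF_2\,dt$. The same holds for every compact subset of $X$, and the lemma follows.
\end{proof}

\section{The dual measure and the proof of Theorem \ref{thm:main}}\label{sec:main}

Write $\langle f\rangle_s=\frac1{2\pi}\int_0^{2\pi}f(x+is)\,dx$. Let $n\ge2$, and put
\[
T=T_n^\E/\cW_n,\qquad \tau=(T\circ\psi)e^{in\zeta}.
\]
Then $|\tau|\le1$ and $\tau(i\infty)=1/\cW_n$. When $s=Y/n\le1$, the function $T\circ L_\zeta$ is admissible for $\ell_Y(u_\zeta)$. By subharmonicity,
\begin{equation}\label{easy}
A_Y(Y/n)\le-\langle\log|\tau|\rangle_{Y/n}\le\log\cW_n .
\end{equation}
We must prove the opposite inequality asymptotically.

By the Hahn--Banach theorem, there is a measure $\nu$ on $\E$ with $\|\nu\|=1$ that annihilates polynomials of degree less than $n$ and satisfies $\int\xi^nd\nu=\cW_n$. Since $\int T\,d\nu=1$, we have $T\nu=|\nu|=:\lambda$. Define
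\[
R(z)=\int\frac{d\nu(\xi)}{z-\xi},\qquad H=i(R\circ\psi)\psi'e^{-in\zeta},\qquad F=\tau H=i\bigl((TR)\circ\psi\bigr)\psi'.
\]
The functions $H$ and $F$ are holomorphic and periodic on $\HH$, and
\[
|F|\le|H|,\qquad H(i\infty)=\cW_n,\qquad F(i\infty)=1 .
\]

If $\deg p\le n$, then $pR$ is the Cauchy transform of $p\nu$. Take $p=g_z^2Q$, where $Q$ comes from Lemma \ref{lem:bw} with $n-2\deg g_z$ in place of $n$. This gives
\begin{equation}\label{Rbound}
e^{nG(z)}|R(z)|\le C\int\frac{d(z)^2}{|z-\xi|^3}\,d\lambda(\xi),\qquad 2/n\le G(z)\le1 .
\end{equation}
In particular, $|H|\le CM_\lambda$ on the line $\Im\zeta=2/n$. Let $h$ be the Poisson integral of $|H|^{2/3}$ from that line. By Lemma \ref{lem:max},
\begin{equation}\label{major}
|H|^{2/3}\le h\ \text{ on }\ \Im\zeta>2/n,\qquad\langle h\rangle_s\le C\ \text{ for }\ s>2/n .
\end{equation}

Fix $q=3/5$ and $b=-\cos\pi q>0$. With the principal branch, $\Re(-z)^q$ is subharmonic on $\C$. Hence
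\[
v(z)=\Re(-z)^q+b|z|^q
\]
is subharmonic. It is nonnegative and vanishes exactly on $[0,\infty)$. We use it to obtain a stable form of the theorem of Neuwirth and Newman \cite{NN} that positive $H^{1/2}$ functions are constant.

In the rest of the proof, $Y_j\to\infty$ and $s_j=Y_j/n_j\to0$. A subscript $j$ refers to degree $n_j$, and $\ell_j(\zeta)=\ell_{Y_j}(u_\zeta)$.

\begin{lemma}\label{lem:key}
If $\E$ is rough, then the function
\begin{equation}\label{defect}
v(F_j)+\bigl(e^{-\ell_j}|H_j|-|F_j|\bigr)_+,
\end{equation}
evaluated at $x+is_j$, tends to $0$ in measure on $[0,2\pi]$.
\end{lemma}

\begin{proof}
Suppose not. Along a subsequence, \eqref{defect} exceeds some $\eps>0$ on sets of measure at least $\eps$. By Lemma \ref{lem:max} and \eqref{major}, we can discard half of this measure so that $M_{\lambda_j}$ and $h_j$ are uniformly bounded on the rest. Lemma \ref{lem:rough} gives points $\zeta_j=x_j+is_j$ there whose blow-ups $(u_j,\phi_j)$ converge to a pair $(u,\phi)$ with $\phi$ twisting.

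Let $L_j=L_{\zeta_j}$. Let $\tilde\nu_j$ and $\tilde\lambda_j$ be the images of $\nu_j/s_j$ and $\lambda_j/s_j$ under $L_j^{-1}$, and let
\[
\tilde R_j(w)=\int\frac{d\tilde\nu_j(\xi)}{w-\xi}=\psi'(\zeta_j)R_j(L_jw).
\]
These measures are supported in $|\xi|\ge c$, and the bound on $M_{\lambda_j}(\zeta_j)$ says that
\begin{equation}\label{tail}
\sup_j\int(1+|\xi|)^{-3}d\tilde\lambda_j(\xi)<\infty .
\end{equation}

We first show that $e^{Y_ju_j}\tilde R_j$ is bounded in $L^1$ on each disk $|w|\le\rho$. For large $j$ we have $G\circ L_j=s_ju_j\le1$ on the disk. At its points with $Y_ju_j\ge2$, \eqref{Rbound} gives
\[
e^{Y_ju_j(w)}|\tilde R_j(w)|\le C_\rho\int\min\bigl(|w-\xi|^{-1},|w-\xi|^{-3}\bigr)\,d\tilde\lambda_j(\xi).
\]
By \eqref{tail}, the right-hand side is bounded in $L^1$ on the disk and is uniformly bounded near $0$. In particular, $\tilde R_j(0)$ and $\tilde R_j'(0)$ are bounded. At the remaining points $e^{Y_ju_j}\le e^2$, and we use
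\[
\tilde R_j(w)=\tilde R_j(0)+\tilde R_j'(0)w+\int\frac{w^2}{\xi^2(w-\xi)}\,d\tilde\nu_j(\xi).
\]
This is also bounded in $L^1$ on the disk, by \eqref{tail}.

Let $f_j$ be extremal for $\ell_{Y_j}(u_j)$. On $|w|<Y_j$, put
\[
S_{1,j}=f_j\tilde R_j,\qquad S_{2,j}=(T_j\circ L_j)\tilde R_j .
\]
Both are dominated by $e^{Y_ju_j}|\tilde R_j|$. Since $|f_j|\le1$ on the support of $\tilde\nu_j$,
\[
|\db S_{1,j}|=\pi|f_j\tilde\nu_j|\le\pi\tilde\lambda_j=\db S_{2,j}.
\]
The Cauchy transform is compact from measures on a disk to $L^1_{\rm loc}$. So along a subsequence $S_{l,j}\to S_l$ in $L^1_{\rm loc}(\C)$, and $|\db S_1|\le\db S_2$. On each compact subset of $\phi(\HH)$ we eventually have $u_j>0$. Thus $S_l$ is holomorphic on $\phi(\HH)$, and the convergence is locally uniform there.

Set $F_{l,j}=i(S_{l,j}\circ\phi_j)\phi_j'$. From the definitions,
\[
F_{2,j}(\omega)=F_j(x_j+s_j\omega),\qquad|F_{1,j}(\omega)|\le|H_j(x_j+s_j\omega)|,\qquad|F_{1,j}(i)|=e^{-\ell_j(\zeta_j)}|H_j(\zeta_j)| .
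\]
These functions converge on $\HH$ to $F_{l,\infty}=i(S_l\circ\phi)\phi'$. The majorants $h_j(x_j+s_j\omega)$ are defined for $\Im\omega>2/Y_j$ and are bounded at $\omega=i$. By Harnack's theorem, $|F_{l,\infty}|^{2/3}$ has a harmonic majorant on $\HH$. Transplanted to the disk, both limits therefore belong to $H^{2/3}$.

Lemma \ref{lem:jump} now shows that $F_{2,\infty}\ge0$ and $|F_{1,\infty}|\le F_{2,\infty}$ almost everywhere on $\R$. Since $q<2/3$, the subharmonic function $v(F_{2,\infty})$ is at most the Poisson integral of its boundary values, which vanish. Hence $F_{2,\infty}$ takes values in $[0,\infty)$ and is constant. By Smirnov's theorem, $|F_{1,\infty}|\le F_{2,\infty}$ throughout $\HH$. Evaluating at $\omega=i$, we see that \eqref{defect} tends to $0$ at $\zeta_j$. This contradicts the choice of $\zeta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{easy}, it suffices to show that $\log\cW_{n_j}\le\langle\ell_j\rangle+o(1)$ for all sequences as above. All averages are taken at height $s_j$.

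By \eqref{major}, the functions $v(F_j)$ are uniformly integrable. So Lemma \ref{lem:key} gives $\langle v(F_j)\rangle\to0$. Since $F_j(i\infty)=1$, subharmonicity gives
\[
\langle\Re(-F_j)^q\rangle\ge-b,\qquad\langle\log|F_j|\rangle\ge0 .
\]
The first inequality implies $\langle|F_j|^q\rangle\le1+o(1)$. Hence
\[
\bigl\langle|F_j|^q-1-q\log|F_j|\bigr\rangle\le o(1).
\]
The function $t-1-\log t$ is nonnegative and is small only near $t=1$, so $|F_j|\to1$ in measure. Lemma \ref{lem:key} then shows that $(\log|H_j|-\ell_j)_+\to0$ in measure. These functions are at most $\log_+|H_j|$, and so they are uniformly integrable. Finally,
\[
\log\cW_{n_j}=\log|H_j(i\infty)|\le\langle\log|H_j|\rangle\le\langle\ell_j\rangle+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The second assertion follows from Theorem \ref{thm:main}, \eqref{uc} and \eqref{bounded}. For the first, suppose that $\cW_{n_j}\to1$ with $n_j\to\infty$. Then $|\tau_j|\to1$ in measure at height $1/n_j$. By Lemma \ref{lem:rough}, there are points $\zeta_j$ at this height with $|\tau_j(\zeta_j)|\to1$ whose blow-ups converge, with twisting limit $\phi$. Since $|T_j\circ L_{\zeta_j}|\le\exp u_{\zeta_j}$, a subsequence of these polynomials converges to an entire function $f$. We have $|f(\phi(\omega))e^{i\omega}|\le1$, with equality at $\omega=i$. So $f\circ\phi$ is a nonzero multiple of $e^{-i\omega}$. By \eqref{privalov}, $\phi$ is not twisting, a contradiction.
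\end{proof}

\section{Self-similar quasidisks}\label{sec:ss}

Let $\E$ be as in Definition \ref{def:ss}. Constants may now depend on $\E$. The map $\Psi$ extends to a quasisymmetric homeomorphism of the plane \cite[Chapter 5]{Pom}, so all blow-ups of $\E$ lie in one compact set.

The set $\E$ is rough. Indeed, suppose that $\phi_{x_j+is_j}$ converges to an affine map, with $s_j\to0$, and let $L_j=L_{x_j+is_j}$. By quasisymmetry, $L_j^{-1}(\partial\E)$ converges locally to a line. Choose $\gamma_j$ for the disk with centre $\psi(x_j)$ and radius $|L_j'|$. A subsequence of $L_j^{-1}\circ\gamma_j$ converges to a M\"obius map that sends $V\cap\partial\E$ into this line, which is impossible. So Lemma \ref{lem:rough}(iii) holds.

It remains to prove that $A_Y(s)$ converges as $s\to0$. For the snowflake one might expect periodic oscillation, since all its similarity ratios are powers of $3$. It does not occur because the similarities act nonlinearly on harmonic measure.

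Fix a small disk $\Delta$, centred at a real preimage of $v$, with $\psi(\Delta\cap\HH)\subset\frac12V$. Let $I=\frac12\Delta\cap\R$. Suppose that a M\"obius map $\gamma$ is finite on $V$ and satisfies $\gamma(V\cap\E)=\gamma(V)\cap\E$. By lifting and reflection, there is a univalent map $g$ on $\Delta$, real and increasing on $\Delta\cap\R$, such that
\[
\psi\circ g=\gamma\circ\psi\quad\text{on }\Delta\cap\HH .
\]
We call such a map $g$ a \emph{copy}. Copies have two properties.

\begin{enumerate}
\item[(C1)] For all $x\in\R$ and $0<r\le1$, there is a copy with $g(\Delta)\subset B(x,r)$ and $g'\asymp r$ on $I$.
\item[(C2)] As $s\to0$, we have $\ell_Y(u_{g(x)+ig'(x)s})-\ell_Y(u_{x+is})\to0$, uniformly in $x\in I$ and in $g$.
\end{enumerate}
Property (C1) is Definition \ref{def:ss} transported by the quasisymmetric map $\Psi^{-1}$. For (C2), note that $\E\cup\psi(\Delta\cap\HH)$ contains a neighbourhood of $\psi(\overline I)$. By Koebe's theorem, $\gamma$ and $g$ are uniformly close to affine maps on small scales. In particular, $G\circ\gamma=(1+o(1))g'(x)G$ near $\psi(x)$. So the difference of the two blow-ups tends to $0$ locally uniformly.

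The next lemma produces copies of almost exactly prescribed size. It is a version of the familiar principle that a nonlinear conformal system is non-lattice.

\begin{lemma}\label{lem:dense}
Let $\delta>0$ and $x_1\in I$. There is $p>0$ such that, for all $x\in\R$ and $0<r\le p$, some copy $g$ satisfies
\[
g(I)\subset(x,x+r/p),\qquad|\log(g'(x_1)/r)|<\delta .
\]
\end{lemma}

\begin{proof}
Choose two copies $g_0$ and $f$ with disjoint images in $\frac12\Delta$, whose M\"obius maps send $V$ into $V$. Any word in $g_0$ and $f$, followed by any copy, is again a copy. The map $g_0$ has an attracting fixed point $x_0\in I$. We work in its K\oe nigs coordinate, where $x_0=0$ and $g_0(\zeta)=\alpha\zeta$ with $0<\alpha<1$. Here $a:=f(0)\ne0$.

We claim that $f$ is not affine in this coordinate. The Schwarzian derivative of $\psi$ in this coordinate, viewed as a quadratic differential, is invariant under $g_0$ and $f$. Invariance under $g_0$ extends it to all of $\HH$. If $f$ were affine, the commutator of $f$ and $g_0$ would be a nontrivial translation. Its conjugates by powers of $g_0$ include arbitrarily small translations. So the Schwarzian would be constant, and then zero by invariance under $g_0$. But then $\partial\E$ would contain an arc of a circle or line.

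Thus $\log f'(\alpha^ka)-\log f'(0)$ tends to $0$ and is nonzero for large $k$. Fix $k$ so that this number, $\eta$, satisfies $0<|\eta|<\delta/4$. Fix $l$ with $l|\eta|\ge|\log\alpha|$. Consider the words
\[
B_0=g_0^Nfg_0^Nf,\qquad B_1=g_0^{2N-k}fg_0^kf,\qquad W_{j,m}=g_0^mB_1^jB_0^{l-j}g_0^N,
\]
where $0\le j\le l$ and $m\ge0$. Apply $W_{j,m}$ to $x_1$ and let $N\to\infty$. Each $f$ is evaluated at a point tending to $0$, except for one in each $B_1$, which is evaluated at a point tending to $\alpha^ka$. Hence, uniformly in $j$ and $m$,
\[
W_{j,m}(x_1)\to x_0,\qquad\log W_{j,m}'(x_1)=C_N+j\eta+m\log\alpha+o(1).
\]
The same holds in the original coordinate, with a different $C_N$. For large $N$, these logarithms come within $\delta/2$ of every point of some half-line $(-\infty,C)$. By Koebe's theorem, we can also arrange that $\log g_1'$ varies by less than $\delta/2$ between $x_0$ and $W_{j,m}(x_1)$, for every copy $g_1$. Fix such an $N$.

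By (C1), there is a copy $g_1$ with $g_1(I)\subset(x,x+r/p)$ and $g_1'(x_0)\ge cr/p$. If $p$ is small, then $\log(r/g_1'(x_0))<C$. So $g=g_1\circ W_{j,m}$ works for suitable $j$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:koch}]
Fix $Y$, and let $\ell$ be either $\ell_Y$ or $-\ell_Y$. Let $A(J,s)$ be the mean of $\ell(u_{x+is})$ over $x\in J$. We shall prove that
\begin{equation}\label{doeblin}
\limsup_{s\to0}A([0,2\pi],s)\le a:=\liminf_{s\to0}A(I,s).
\end{equation}
Using both signs, we conclude that $A_Y(0):=\lim_{s\to0}A_Y(s)$ exists. Theorem \ref{thm:main} then shows that $\log\cW_n$ converges to $\lim_{Y\to\infty}A_Y(0)$. This limit is positive by Corollary \ref{cor}.

Let $0<\eps<1/4$. Choose $0<\delta<\eps$ so that $\ell(u_{x+is})$ changes by less than $\eps$ when $\log s$ changes by at most $2\delta$. Cut $I$ into finitely many intervals on which $\log g'$ oscillates by less than $\delta$ for every copy $g$. One of them, $J$, satisfies $A(J,\sigma)<a+\eps$ for arbitrarily small $\sigma$. Call such $\sigma$ \emph{good} if, in addition, the error in (C2) at height $\sigma$ is less than $\eps$. Fix $x_1\in J$, and take $p$ from Lemma \ref{lem:dense}.

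Let $\sigma$ be good and $r=s/\sigma\le p$. By Lemma \ref{lem:dense} and (C2), every interval of length $r/p$ contains an interval $g(J)$ with
\begin{equation}\label{goodcopy}
|g(J)|\ge r|J|/2,\qquad A(g(J),s)\le a+C\eps .
\end{equation}

Choose $N$ with $(1-p|J|/2)^N<\eps$. Choose good numbers $\sigma_1<\dots<\sigma_N$ with very small ratios $\sigma_{k-1}/\sigma_k$, and put $r_k=s/\sigma_k$. We cover most of $[0,2\pi]$ in $N$ steps. At step $k$, cut each remaining interval into pieces of length $r_k/p$ and discard the short leftover. From each piece remove an interval satisfying \eqref{goodcopy}.

Each step removes at least the fraction $p|J|/2$ of every piece. Before step $k\ge2$ there are $O(p/r_{k-1})$ remaining intervals. So the discarded length is
\[
O\Bigl(\frac{r_1}{p}+\sum_{k=2}^N\frac{\sigma_{k-1}}{\sigma_k}\Bigr),
\]
which is less than $\eps$ for all small $s$. The removed intervals are disjoint and cover $[0,2\pi]$ up to length $O(\eps)$. As $\ell$ is bounded, $A([0,2\pi],s)\le a+O(\eps)$. This proves \eqref{doeblin}.
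\end{proof}

\section{Julia sets and the Mandelbrot set}\label{sec:dyn}

We use Zdunik's theorem \cite{Zdu}: harmonic measure on a connected polynomial Julia set is singular to length, unless the Julia set is a circle or a segment. By fact (a) of Section \ref{sec:jump}, the map $\psi$ is twisting in all other cases.

\begin{proof}[Proof of Theorem \ref{thm:julia}]
For a disk or a segment, $\cW_n$ is constant. Exclude these cases, and conjugate the polynomial $P$ so that it is monic. Then $G\circ P=mG$ and $P(\psi(\zeta))=\psi(m\zeta)$.

We show that $\K$ is rough. Recentring preserves the twisting property, so it suffices to consider a limit $(u,\phi)$ of blow-ups at points $\zeta_j=x_j+im^{-k_j}$ with $k_j\to\infty$. The polynomials $\Theta_j=P^{\circ k_j}\circ L_{\zeta_j}$ satisfy
\[
G\circ\Theta_j=u_{\zeta_j},\qquad\Theta_j(\phi_{\zeta_j}(\omega))=\psi(m^{k_j}x_j+\omega).
\]
By the first identity they are locally bounded. A subsequence converges to an entire function $\Theta$ with $\Theta\circ\phi=\psi(\theta+\cdot)$ for some real $\theta$. By \eqref{privalov}, $\phi$ is twisting. So $\K$ is rough by Lemma \ref{lem:rough}.

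By \eqref{KB}, the formula $\Lambda(n/m^k)=\cW_n(\K)$ defines a function on the positive $m$-adic rationals, and $\Lambda(mt)=\Lambda(t)$. Any two such rationals become large integers after multiplication by a high power of $m$. Corollary \ref{cor} therefore shows that $\Lambda$ is uniformly continuous in $\log t$. It extends continuously to $(0,\infty)$.
\end{proof}

For the Mandelbrot set we use the results of Douady and Hubbard; see \cite[Chapter VIII]{CG}. Let $P_c(z)=z^2+c$, and let $G_c$ be its escape rate. Let $\psi_c(\zeta)$ be the inverse B\"ottcher map evaluated at $e^{-i\zeta}$, defined for $\Im\zeta>G_c(0)$. Both depend continuously on $c$. The set $\M$ is a continuum of capacity $1$, and the polynomials $q_k(c)=P_c^{\circ k}(c)$ satisfy
\begin{equation}\label{DH}
G_c(q_k(c))=2^kG_\M(c),\qquad q_k(c)=\psi_c(2^k\zeta)\ \text{ for }c=\psi_\M(\zeta).
\end{equation}
Much finer similarities between $\M$ and $\K_c$ at typical parameters are known \cite{GS}, but \eqref{DH} is all we need.

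\begin{proof}[Proof of Theorem \ref{thm:mandel}]
Let $x$ be uniform in $[0,2\pi]$ and $\zeta=x+i2^{-k}$. Together with the blow-up of $\M$ at $\zeta$, consider
\[
c=\psi_\M(\zeta),\qquad\theta=2^kx\bmod2\pi,\qquad\Theta=q_k\circ L_\zeta .
\]
By Lemma \ref{lem:tight} and \eqref{DH}, the joint laws are tight. Let $\mathbb Q$ be a limit along a sequence $k_j\to\infty$. Since $L_\zeta'\to0$, we have $\mathbb Q$-almost surely
\begin{equation}\label{limM}
u=G_c\circ\Theta,\qquad\Theta\circ\phi=\psi_c(\theta+\cdot).
\end{equation}
The map $\psi_\M$ has radial limits almost everywhere. By the Riemann--Lebesgue lemma, $c$ and $\theta$ are therefore independent under $\mathbb Q$, with $c$ distributed as $\mu_\M$ and $\theta$ uniform. Almost surely $c\notin\{0,-2\}$, so $\psi_c$ is twisting. By \eqref{privalov}, so is $\phi$. Hence $\M$ is rough.

Now let $t$ be uniform in $[0,1]$ and independent of the rest, and put $\omega=t+iy$. Let $u^c_{\theta+\omega}$ be the blow-up of $\K_c$ at $\theta+\omega$. By \eqref{recentre} and \eqref{limM},
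\begin{equation}\label{kappa}
u^\omega=u^c_{\theta+\omega}\circ\kappa,\qquad
\kappa(w)=\frac{\Theta(\phi(\omega)+y\phi'(\omega)w)-\Theta(\phi(\omega))}{y\phi'(\omega)\,\Theta'(\phi(\omega))}.
\end{equation}
We claim that $\kappa$ tends to the identity in probability as $y\to0$, uniformly over all limits $\mathbb Q$.

These limits form a tight family. So it suffices to take $(\phi_l,\Theta_l)\to(\phi,\Theta)$, with $\phi_l,\phi$ univalent and $\Theta$ nonconstant, and $y_l\to0$, and to prove convergence in measure in $t$. A univalent map has image of bounded spherical area. By the Cauchy--Schwarz inequality, the spherical distance $\varrho$ satisfies
\[
\int_0^1\varrho\bigl(\phi_l(t+iy),\phi_l(t+iy')\bigr)\,dt\le C|y-y'|^{1/2}.
\]
Hence both $\phi_l(t+iy_l)$ and $\phi_l(t+2iy_l)$ converge in measure to the boundary value $\phi(t)$. By Koebe's theorem, $y_l\phi_l'(t+iy_l)\to0$ in measure. Almost everywhere $\phi(t)$ is finite and $\Theta'(\phi(t))\ne0$. The claim follows.

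Apply $\ell_Y$ to \eqref{kappa} and take expectations, using Lemma \ref{lem:tight} for the sets $\K_c$ together with \eqref{bounded} and \eqref{uc}. If $y_j\to y\in(0,2\eta]$, we get
\begin{equation}\label{compare}
\Bigl|\lim_{j\to\infty}A_Y^\M(2^{-k_j}y_j)-\int A_Y^{\K_c}(y)\,d\mu_\M(c)\Bigr|\le\rho_Y(\eta).
\end{equation}
Here $\rho_Y(\eta)$ does not depend on $\mathbb Q$ and tends to $0$ as $\eta\to0$.

Let $e_\E(Y)$ denote the upper limit in Theorem \ref{thm:main}, and let $\Lambda_c$ be the function of Theorem \ref{thm:julia} for $\K_c$. Given $n_j\to\infty$, choose $k_j$ with $y_j:=2^{k_j}Y/n_j\in[\eta,2\eta]$. Pass to a subsequence along which $y_j\to y$ and the joint laws converge. Then
\[
\cW_{n_j}(\K_c)=\Lambda_c(Y/y_j)\to\Lambda_c(Y/y).
\]
So \eqref{compare} gives
\begin{multline*}
\limsup_{n\to\infty}\Bigl|\log\cW_n(\M)-\int\log\cW_n(\K_c)\,d\mu_\M(c)\Bigr|\\
\le e_\M(Y)+\rho_Y(\eta)+\int\sup_{y\le2\eta}\bigl|A_Y^{\K_c}(y)-\log\Lambda_c(Y/y)\bigr|\,d\mu_\M(c).
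\end{multline*}
The last integrand is bounded by \eqref{bounded}. As $\eta\to0$ it tends to $e_{\K_c}(Y)$, by \eqref{uc} and Theorem \ref{thm:julia}. Let $\eta\to0$ and then $Y\to\infty$. By Theorem \ref{thm:main} and dominated convergence, the right-hand side tends to $0$.

Finally, $\K_c=-\K_c$, so $\cW_{2^k}(\K_c)=\cW_1(\K_c)=\max_{\K_c}|z|$.
\end{proof}

\section{Outlook and perspective}\label{sec:out}

Theorem \ref{thm:main} identifies the limit for the snowflake through a local extremal problem, but we have no closed form for it. Nor do we know whether the limit is less than $2$ for every self-similar quasidisk. That would agree with the view expressed in \cite{CER} that the limit $2$ is tied to the $S$-property.

The theorem gives convergence of $\cW_n$ for any rough continuum whose laws $\PP_s$ converge. Random curves such as SLE are natural candidates, though we have not verified the hypotheses for them. It would also be desirable to have a single formula that combines Theorem \ref{thm:main} with the two-sided term found for analytic arcs in \cite{BERW}.

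\appendix

\section{Dzyadyk's polynomials}

\begin{proof}[Proof of Lemma \ref{lem:dz}]
Write $z=\psi(x+is)$ and $w_t=\psi(x+t+is)$. A normalised Jackson kernel of sufficiently high fixed order is a trigonometric polynomial $J\ge0$ of degree at most $1/s$ with
\[
\int_{-\pi}^\pi J(t)\,dt=1,\qquad\int_{-\pi}^\pi J(t)(1+|t|/s)^{2\beta}dt\le C .
\]
For $\xi\in\E$ we have $1/(\Psi(w)-\xi)=\sum_{k\ge1}p_{k-1}(\xi)w^{-k}$, where $p_{k-1}$ is a polynomial of degree $k-1$. Hence $\int J(t)(w_t-\xi)^{-1}dt$ agrees on $\E$ with a polynomial $p$ of degree at most $1/s-1$. Put $g_z(\xi)=1-(z-\xi)p(\xi)$. Then $g_z(z)=1$, and on $\E$,
\[
g_z(\xi)=\int_{-\pi}^\pi J(t)\,\frac{w_t-z}{w_t-\xi}\,dt .
\]
By \eqref{koebe},
\[
|w_t-z|\le Cd(z)(1+|t|/s)^\beta,\qquad\frac{|z-\xi|}{|w_t-\xi|}\le1+\frac{|z-w_t|}{d(w_t)}\le C(1+|t|/s)^\beta .
\]
Multiplying these bounds and integrating against $J$ completes the proof.
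\end{proof}

\end{document}
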